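\documentclass[11pt]{amsart}

\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{amsthm,amssymb,amsfonts,mathtools,enumerate}
\usepackage[a4paper, left = 2.5cm, right = 2.5cm, top = 2.5cm, bottom = 2.5cm, headsep = 1.2cm]{geometry}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{theorem}{Theorem}
\newtheorem{lm}[thm]{Lemma}
\newtheorem{pr}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{df}[thm]{Definition}
\theoremstyle{remark}
\newtheorem*{question}{Question}

\newcommand{\cftf}{$C(4)$--$T(4)$}
\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Fol}{Fol}
\DeclareMathOperator{\ent}{ent}
\DeclareMathOperator{\cen}{cen}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\diam}{diam}

\title[Uniform exponential growth of Helly groups]
{Almost fixed points and uniform exponential growth for Helly groups and injective spaces}
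\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Helly groups form a large class of nonpositively curved groups, containing Garside groups, Artin groups of type FC and finitely presented graphical \cftf{} groups.
We prove that every finitely generated subgroup of a Helly group is virtually abelian or uniformly non-amenable, with a constant depending only on the ambient group. In particular, Helly groups that are not virtually abelian have uniform exponential growth.
The same holds for all groups acting properly and coboundedly on injective metric spaces.
These results come from a fixed point theorem for isometries that almost preserve a probability measure.
\end{abstract}

\maketitle

\section{Introduction}

The Helly property for balls is a form of nonpositive curvature. A connected graph is \textbf{Helly} if every family of pairwise intersecting balls has a common vertex, and a geodesic metric space is \textbf{injective} if its closed balls have the same property. A \textbf{Helly group} is a group acting geometrically on a Helly graph. Examples include hyperbolic groups, cocompactly cubulated groups and finitely presented graphical \cftf{} groups \cite{Helly}, as well as Garside groups and Artin groups of type FC \cite{HuOs}. Every Helly group acts properly and coboundedly on an injective space \cite[Theorem~1.5]{Helly}, and so does every hierarchically hyperbolic group \cite{HHP}. Here and below, proper means metrically proper.

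Let $S$ be a finite symmetric subset of a group, and let $B_S(m)$ be the set of products of at most $m$ elements of $S$. The \textbf{entropy} and the \textbf{F{\o}lner constant} of $S$ are
\[
\ent(S)=\lim_{m\to\infty}\frac{\log|B_S(m)|}{m},
\qquad
\Fol(S)=\inf_F\,\max_{s\in S}\frac{|sF\setminus F|}{|F|},
\]
where $F$ runs over the nonempty finite subsets of $\langle S\rangle$. A finitely generated group has \textbf{uniform exponential growth} if $\ent(S)$ is bounded away from zero over its generating sets. It is \textbf{uniformly non-amenable} \cite{ABLRSV} if the same is true of $\Fol(S)$. The second property implies the first, since taking $F=B_S(m)$ gives $\ent(S)\geq\log(1+\Fol(S))$.

Gromov asked whether exponential growth is always uniform \cite{Gromov}. Wilson found counterexamples \cite{Wilson}, but the question has remained open for the main classes of nonpositively curved groups; see \cite{BF}. We answer it for Helly groups and for all their subgroups.

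\begin{theorem}\label{thm:A}
Let $G$ be a Helly group or, more generally, a group acting properly and coboundedly on an injective metric space. There is $\eps>0$ such that, for every finite symmetric $S\subset G$, either $\langle S\rangle$ is virtually abelian, or
\[
\Fol(S)\geq\eps\quad\text{and}\quad\ent(S)\geq\log(1+\eps).
\]
\end{theorem}

\begin{theorem}\label{thm:B}
For all $n$ and $b$ there is $\eps>0$ with the following property. Let $G$ act by automorphisms on a Helly graph of combinatorial dimension at most $n$, and assume that subgroups with bounded orbits have order at most $b$. Then the conclusion of Theorem~\ref{thm:A} holds for $G$ with this $\eps$.
\end{theorem}

As in \cite{HaeOsa}, the \textbf{combinatorial dimension} of a graph is the topological dimension of the injective hull of its vertex set. In Theorem~\ref{thm:B} the graph need not be locally finite and the action need not be cocompact.

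Behind both theorems is a fixed point theorem that involves no properness assumption. We call an injective space \textbf{$(n,C)$-thin}, where $C\geq0$, if it contains no isometric copy of a cube $[0,w]^{n+1}$ with the $\ell^\infty$ metric and $w>C$. For a set of isometries $T$, put $e=(2n+1)!$ and
\[
T_0=T,\qquad T_{j+1}=\{[g^e,h^e] : g,h\in T_j\}.
\]

\begin{theorem}\label{thm:C}
For every $n$ there are $\eps>0$ and $K$ such that the following holds. Let $X$ be an $(n,C)$-thin injective space and let $\mu$ be a finitely supported probability measure on $X$. Let $T$ be the set of all isometries $g$ such that $g\mu$ is within $\eps$ of $\mu$ in total variation. Then some point of $X$ is moved at most $KC$ by every element of $T_n$. In particular, if $X$ has topological dimension at most $n$, then $T_n$ has a common fixed point.
\end{theorem}

We now describe what was known. Uniform exponential growth was proved for non-elementary hyperbolic groups by Koubi \cite{Koubi}, for linear groups of exponential growth by Eskin, Mozes and Oh \cite{EMO} and Breuillard and Gelander \cite{BG}, and for subgroups of mapping class groups that are not virtually abelian by Mangahas \cite{Mangahas}. Kar and Sageev treated free actions on CAT(0) square complexes \cite{KS}. Further classes of cubulated and hierarchically hyperbolic groups were treated in \cite{GJN,ANS}. These arguments find short generators of a free semigroup by means of hyperbolic spaces, hyperplanes or linear representations, and no such structure is known for a general Helly group. For Helly groups, Haettel and Osajda proved that torsion subgroups are finite \cite{HaeOsa}. Dru\c{t}u, Spriano and Zbinden proved that a Helly group is virtually cyclic, has linear divergence or is acylindrically hyperbolic \cite{DSZ}. Neither result gives a bound on growth that is independent of the generating set.

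Part of our proof resembles the argument by which Duda and Gui showed that torsion subgroups of graphical \cftf{} groups are finite \cite{DG}. They use the Helly property to turn a pairwise intersecting family of translates into a fixed point. The choices this provides are not uniform, so they restart their construction whenever a choice fails, and show that the failures form a strictly descending chain. In our setting, the family consists of balls sampled from an almost invariant measure. The Helly property gives a point in all the sampled balls. If new samples miss this point, we start again, and each failure leaves behind a pair of tangent balls. Thinness bounds the length of the resulting chain.

Several ideas are borrowed. Studying the minima of an averaged distance function goes back to the work of Adams and Ballmann on amenable groups \cite{AB}, and an induction on dimension in that setting is due to Caprace and Lytchak \cite{CL}. Our sampling procedure resembles Clarkson's algorithm for linear programming \cite{Clarkson}. The use of translation lengths to control solvable groups comes from \cite{GS,Conner}.

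Coboundedness is needed in Theorem~\ref{thm:A}, since every finitely generated group acts properly on the injective hull of its Cayley graph. Our proof gives no explicit constants and produces no free subgroups. It also says nothing about spaces containing a Euclidean plane, whose injective hulls are never thin. We leave the following open.

\begin{question}
Does the conclusion of Theorem~\ref{thm:A} hold for CAT(0) groups? Does it hold for systolic groups, and in particular for finitely presented $C(6)$ groups?
\end{question}

We end with an application to the \textbf{volume entropy} $h(M)$ of a closed Riemannian manifold $M$, that is, the exponential growth rate of the volume of balls in its universal cover. No curvature bound is assumed.

\begin{theorem}\label{thm:D}
Let $G$ be as in Theorem~\ref{thm:A}. There is $c>0$ such that $h(M)\diam(M)\geq c$ for every closed connected Riemannian manifold $M$ admitting a homomorphism $\pi_1(M)\to G$ whose image is not virtually abelian.
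\end{theorem}

\subsection*{Structure of the paper}
Section~\ref{sec:prelim} fixes notation, and Section~\ref{sec:thin} contains the properties of thin spaces that we use. In Section~\ref{sec:median} we study medians of almost invariant measures. In Section~\ref{sec:helly} we prove a Helly property for random balls. The two are combined in Section~\ref{sec:fix} to give the main technical statement. Section~\ref{sec:alg} contains the algebraic part of the argument. Theorems~\ref{thm:A}--\ref{thm:C} are proved in Section~\ref{sec:proofs}, and Theorem~\ref{thm:D} in the last section.

\section{Preliminaries}\label{sec:prelim}

\subsection{Injective spaces}
A \textbf{ball} in a metric space $X$ is a pair $(z,r)\in X\times[0,\infty)$. It \textbf{contains} $x$ if $d(x,z)\leq r$. Two balls $(z,r)$ and $(z',r')$ \textbf{meet} if $d(z,z')\leq r+r'$. We give the set of balls the metric $d(z,z')+|r-r'|$, and isometries of $X$ act on it through the first coordinate. We write $t^+=\max(t,0)$.

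A function $f\colon X\to\R$ is \textbf{admissible} if $f(x)+f(x')\geq d(x,x')$ for all $x,x'$. Distance functions are admissible, and so are their convex combinations. We use the following retraction, which is due to Dress \cite{Dress}.

\begin{pr}[{\cite[Propositions 3.1 and 3.7]{Lang}}]\label{pr:retraction}
Let $X$ be injective. There is a map $p$ from the set of admissible functions to $X$ such that
\[
d(p(f),x)\leq f(x),\qquad d(p(f),p(f'))\leq\sup|f-f'|,\qquad p(f\circ g^{-1})=g\,p(f)
\]
for all admissible $f,f'$, all $x\in X$ and all isometries $g$.
\end{pr}

Let $\mathcal B$ be a finite nonempty list of balls. The function
\[
f_{\mathcal B}(x)=\min_{(z,r)\in\mathcal B}\bigl(r+d(z,x)\bigr)+\tfrac12\max_{(z,r),(z',r')\in\mathcal B}\bigl(d(z,z')-r-r'\bigr)^+
\]
is admissible. The \textbf{center} of $\mathcal B$ is $\cen(\mathcal B)=p(f_{\mathcal B})$. It depends equivariantly on $\mathcal B$. Moving each ball by at most $\eta$ moves the center by at most $2\eta$. If the balls pairwise meet, then they all contain the center.

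The \textbf{translation length} of an isometry $g$ is $\tau(g)=\lim_m d(x,g^mx)/m$.

\begin{lm}\label{lm:elliptic}
Let $X$ be injective. Every finite group acting on $X$ fixes a point. If $\tau(g)=0$, then $\inf_xd(x,gx)=0$.
\end{lm}

\begin{proof}
For a finite group $F$, apply $p$ to the invariant function $\max_{g\in F}d(gx,\cdot)$. If $\tau(g)=0$ and $\eta>0$, then $f=\sup_{m\in\mathbb Z}(d(g^mx,\cdot)-\eta|m|)$ is finite and admissible, and $|f\circ g^{-1}-f|\leq\eta$. Hence $g$ moves $p(f)$ by at most $\eta$.
\end{proof}

\subsection{Measures and sequences}\label{sec:seq}
All measures are finitely supported probability measures. Two measures on a metric space are \textbf{$(\kappa,\delta)$-close} if they have a coupling under which the two points are more than $\kappa$ apart with probability at most $\delta$. Both parameters add when couplings are composed. Being $(0,\delta)$-close means being within $\delta$ in total variation.

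Fix a nonprincipal ultrafilter $\omega$ on $\mathbb N$. In Sections~\ref{sec:almost} and \ref{sec:fix}--\ref{sec:proofs} we work with a sequence of groups $G_i$ acting on $(n,C_i)$-thin injective spaces $X_i$, where $n$ is fixed. Points, numbers, functions and measures then come in sequences, and we usually omit the index $i$. Limits are taken along $\omega$, and statements are meant for $\omega$-almost all $i$. A \textbf{constant} is a number independent of $i$. We write $t=O(C)$ if $|t_i|\leq kC_i$ for some constant $k$. The case $C_i=0$ is allowed, and then $t=O(C)$ means $t=0$. Let $\Lambda$ be the real vector space of sequences of reals modulo those that are $O(C)$, and let $\mathbf G=\prod_\omega G_i$ be the ultraproduct.

\begin{df}
A \textbf{rate} is a sequence $\eps$ of positive numbers tending to $0$. Let $\mu$ be a sequence of measures on $X$, or on the set of balls of $X$. An element $g\in\mathbf G$ \textbf{preserves $\mu$ at rate $\eps$} if $g\mu$ and $\mu$ are $(O(C),O(\eps))$-close. A subgroup preserves $\mu$ at rate $\eps$ if each of its elements does, with constants that may depend on the element.
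\end{df}

The elements preserving $\mu$ at a given rate form a group.

\subsection{A characteristic series}
For a group $\Gamma$, let $\Gamma^\circ$ be the intersection of the kernels of all homomorphisms $\Gamma\to\Sym(2n+1)$. The quotient $\Gamma/\Gamma^\circ$ embeds in a power of a finite group, so it is locally finite. Put
\[
\Gamma_0=\Gamma,\qquad \Gamma_{j+1}=[\Gamma_j^\circ,\Gamma_j^\circ].
\]
These subgroups are characteristic. If $\Gamma\leq\widehat\Gamma$, then $\Gamma_j\leq\widehat\Gamma_j$ for all $j$.

\section{Thin injective spaces}\label{sec:thin}

In the first three lemmas $X$ is an $(n,C)$-thin injective space. Here and in the rest of the paper we put
\[
D=6(n+1)C.
\]

\begin{lm}\label{lm:cross}
There are no balls $(x_k,r_k)$, $(y_k,s_k)$, $0\leq k\leq n$, such that any two balls with different indices meet, and $d(x_k,y_k)>r_k+s_k+C$ for every $k$.
\end{lm}

\begin{proof}
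Suppose there are, and let $w=\min_k(d(x_k,y_k)-r_k-s_k)>C$. For $t\in[0,w]^{n+1}$, the balls
\[
(x_k,\ r_k+t_k),\qquad (y_k,\ d(x_k,y_k)-r_k-t_k),\qquad 0\leq k\leq n,
\]
pairwise meet. Their center $c(t)$ lies in all of them, so $d(c(t),x_k)=r_k+t_k$. Hence $d(c(t),c(t'))\geq\|t-t'\|_\infty$. The reverse inequality follows from Proposition~\ref{pr:retraction}. Thus $c$ is an isometric embedding of the cube, which contradicts thinness.
\end{proof}

The next lemma bounds all the chains that we construct.

\begin{lm}[Chain lemma]\label{lm:chain}
There are no balls $(x_k,a_k)$, $(y_k,b_k)$, $0\leq k\leq n$, such that
\begin{enumerate}
\item $d(x_k,y_k)=a_k+b_k$ for all $k$;
\item $d(x_k,x_l)\leq a_k+a_l+C$ and $d(x_k,y_l)\leq a_k+b_l+C$ for $k\neq l$;
\item $d(x_k,y_l)<a_k+b_l-D$ for $k<l$, and $d(y_k,y_l)<b_k+b_l-D$ for all $k,l$.
\end{enumerate}
\end{lm}

\begin{proof}
Suppose there are. The inequalities in (3) are strict, so we may increase $C$ slightly and assume $C>0$. Put
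\[
r_k=a_k+(3k+1)C,\qquad s_k=b_k-(3k+3)C.
\]
We have $s_k+s_l\geq b_k+b_l-D$. By (3), each $s_k$ is positive and the balls $(y_k,s_k)$ pairwise meet. By (2), the balls $(x_k,r_k)$ pairwise meet. Finally,
\[
r_k+s_l=a_k+b_l+(3(k-l)-2)C.
\]
So $(x_k,r_k)$ meets $(y_l,s_l)$, by (2) if $k>l$ and by (3) if $k<l$, while $d(x_k,y_k)=r_k+s_k+2C$. This contradicts Lemma~\ref{lm:cross}.
\end{proof}

Let $A$ be a finitely generated abelian group acting on $X$. The function $\tau$ is homogeneous and subadditive on $A$, so it extends to a seminorm on $A\otimes\R$. Let $V(A)$ be the associated normed space. An inclusion $A\leq A'$ induces a linear isometric embedding $V(A)\to V(A')$. The next lemma is a coarse form of the fact that normed spaces of finite combinatorial dimension are polyhedral, noted in \cite[Section~4]{DL}.

\begin{lm}\label{lm:norm}
The space $V(A)$ has dimension at most $n$, and it has at most $(2n)!$ linear isometries.
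\end{lm}

\begin{proof}
We may assume $V(A)\neq0$. Let $\Phi$ be the set of derivatives of the norm at its points of differentiability. Then $\Phi=-\Phi$, the norm is the supremum of $\Phi$, and linear isometries permute $\Phi$. So it suffices to show that $|\Phi|\leq2n$.

Otherwise there are unit vectors $v_0,\dots,v_n$ at which the derivatives exist and are distinct up to sign. If $\|v_k\pm v_l\|=2$, then a functional of norm one takes the value $1$ at both $v_k$ and $\pm v_l$, and it is the derivative at both points. Hence $\|v_k\pm v_l\|<2$ for $k\neq l$. Rational multiples of elements of $A$ are dense in $V(A)$. We can therefore find $g_0,\dots,g_n\in A$ and $\lambda>0$ with $\tau(g_k)>\lambda$, and $\tau(g_kg_l^{\pm1})<2\lambda$ for $k\neq l$. For large $m$, the balls $(g_k^{m}x,\lambda m)$ and $(g_k^{-m}x,\lambda m)$ contradict Lemma~\ref{lm:cross}.
\end{proof}

\begin{lm}\label{lm:cobounded}
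Let $G$ act properly and coboundedly on an injective space $X$.
\begin{enumerate}
\item For every $R$, the number of elements moving a point $x$ by at most $R$ is bounded independently of $x$.
\item The space $X$ is $(n,C)$-thin for some $n$ and some $C>0$.
\item Elements of $G$ with translation length zero have finite order.
\end{enumerate}
\end{lm}

\begin{proof}
Let the orbit $Go$ be $R_0$-dense. The elements in (1) are simultaneously conjugate to elements moving $o$ by at most $R+2R_0$, which proves (1).

Put $C=2R_0+1$. If $X$ is not $(n,C)$-thin, then it contains $2^{n+1}$ points at pairwise distance $C$. They give $2^{n+1}$ distinct points of $Go$ at pairwise distance at most $C+2R_0$. By properness, this is impossible for large $n$.

If $\tau(g)=0$, then by Lemma~\ref{lm:elliptic}, for every $m$, some point is moved at most $1$ by each of $g,\dots,g^m$. So (3) follows from (1).
\end{proof}

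\section{Medians of almost invariant measures}\label{sec:median}

\subsection{A single measure}
Let $\mu$ be a measure on an $(n,C)$-thin injective space $X$.

\begin{lm}\label{lm:median}
There are a point $y\in X$ and a symmetric measure $\pi$ on $X\times X$, with both marginals equal to $\mu$, such that $d(z,z')=d(z,y)+d(y,z')$ for all $(z,z')$ in the support of $\pi$.
\end{lm}

\begin{proof}
Let $Z$ be the support of $\mu$. Let $f$ minimize $\sum_z\mu(z)f(z)$ among the admissible functions on $Z$. By linear programming duality, there is a symmetric measure $\pi$ with marginals $\mu$ that is supported on pairs satisfying $f(z)+f(z')=d(z,z')$. The balls $(z,f(z))$ pairwise meet, so they have a common point $y$. The function $d(y,\cdot)$ is admissible and at most $f$ on $Z$. By minimality, it equals $f$ on $Z$.
\end{proof}

We call $y$ a \textbf{median} of $\mu$ and $\pi$ a \textbf{pairing}. Put $f=d(y,\cdot)$. Let $u$ be a function such that $f+u$ is admissible. For $(z,z')$ in the support of $\pi$ we have $u(z)+u(z')\geq0$, so
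\[
I_u(z,z')=[-u(z'),\,u(z)]
\]
is a nonempty interval. Exchanging $z$ and $z'$ replaces this interval by its negative.

\begin{lm}\label{lm:pierce}
There is a set $P=-P$ of at most $2n+1$ reals such that each interval $I_u(z,z')$ is at distance at most $D$ from $P$.
\end{lm}

\begin{proof}
Put $p_0=0$. Given $p_k$, consider the intervals whose left endpoint is greater than $p_k+D$. If there are none, stop. Otherwise choose one, $I_u(z_k,z_k')=[\alpha_k,\beta_k]$, with the least right endpoint, and put $p_{k+1}=\beta_k$.

Suppose that $p_{n+1}$ is defined. Then $\alpha_k>D$ for all $k$, and $\alpha_l>\beta_k+D$ for $k<l$. Since $f+u$ is admissible,
\[
d(z_k,z_l')\leq f(z_k)+f(z_l')+\beta_k-\alpha_l,\qquad d(z_k',z_l')\leq f(z_k')+f(z_l')-\alpha_k-\alpha_l.
\]
So the balls $(z_k,f(z_k))$ and $(z_k',f(z_k'))$ satisfy condition (3) of Lemma~\ref{lm:chain}. They satisfy (1) by the choice of $\pi$, and (2) because they all contain $y$. This is impossible.

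Let $P$ consist of the numbers $\pm p_k$. Consider an interval $[\alpha,\beta]$ with $\alpha>D$, and let $k$ be maximal with $\alpha>p_k+D$. Then $p_{k+1}$ is defined, $p_{k+1}\leq\beta$ and $\alpha\leq p_{k+1}+D$. So the interval is within $D$ of $p_{k+1}$. The case $\beta<-D$ is symmetric, and the remaining intervals are within $D$ of $0$.
\end{proof}

\subsection{Almost invariant measures}\label{sec:almost}
We now pass to sequences. Let $\Gamma\leq\mathbf G$ preserve $\mu$ at rate $\eps$, and let $y$ and $\pi$ be a median and a pairing of $\mu$. An event is \textbf{null} if its probability is $O(\eps)$, and a statement holds \textbf{almost surely} if it holds outside a null event. In such statements the constants in $O(C)$ do not depend on the random point. For $g\in\Gamma$ put
\[
u_g=d(gy,\cdot)-d(y,\cdot).
\]
These functions are $2$-Lipschitz and satisfy
\begin{equation}\label{eq:cocycle}
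u_{gh}=u_g+u_h\circ g^{-1}.
\end{equation}

The error in the next lemma does not depend on $d(y,gy)$ or on the diameter of the support of $\mu$. This is the source of the uniformity in our results.

\begin{lm}\label{lm:short}
Let $g\in\Gamma$, and let $P$ be given by Lemma~\ref{lm:pierce} for $u=u_g$. Then, $\pi$-almost surely, $I_u(z,z')$ lies in the $O(C)$-neighborhood of a single point of $P$.
\end{lm}

\begin{proof}
For $(w,w')$ in the support of $g\pi$ we have $d(w,gy)+d(gy,w')=d(w,w')$, and hence $u(w)\leq-u(w')$. It follows that $(g\mu)\{u>t\}\leq(g\mu)\{-u>t\}$ for every $t$. The measures $g\mu$ and $\mu$ are $(O(C),O(\eps))$-close and $u$ is $2$-Lipschitz. So there are nonnegative $\kappa=O(C)$ and $\delta=O(\eps)$ such that $\mu\{u>t+\kappa\}\leq\mu\{-u>t\}+\delta$ for every $t$. Writing $I_u(z,z')=[\alpha,\beta]$, this reads
\begin{equation}\label{eq:dom}
\pi\{\beta>t+\kappa\}\leq\pi\{\alpha>t\}+\delta.
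\end{equation}

Divide $P$ into clusters, two points lying in the same cluster if their difference is $O(C)$. Let $p^-$ and $p^+$ be the least and the greatest point of a cluster. If $\alpha>p^++D$, then the interval is within $D$ of a point of a higher cluster, so $\beta>p^++D+\kappa$. By \eqref{eq:dom} with $t=p^++D$, we obtain
\[
\pi\{\alpha\leq p^++D\ \text{ and }\ \beta>p^++D+\kappa\}\leq\delta.
\]
Thus, almost surely, an interval within $D$ of this cluster satisfies $\beta\leq p^++D+\kappa$. Since $\pi$ and $P$ are symmetric, almost surely it also satisfies $\alpha\geq p^--D-\kappa$. There are at most $2n+1$ clusters, and every interval is within $D$ of one of them.
\end{proof}

\begin{pr}\label{pr:kernel}
If $g\in\Gamma_1$, then $u_g=O(C)$ $\mu$-almost surely.
\end{pr}

\begin{proof}
Let $U$ be the real vector space spanned by the $u_g$, $g\in\Gamma$. Its elements are Lipschitz, and it is $\Gamma$-invariant by \eqref{eq:cocycle}. For a finite-dimensional subspace $U'\subset U$, let $\Omega(U')$ be the set of linear maps $\lambda\colon U'\to\Lambda$ with the following property: there is a set, not null for $\mu$, on which every $u\in U'$ is within $O(C)$ of a representative of $\lambda(u)$.

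By Lemma~\ref{lm:short}, each $u_g$ is almost surely within $O(C)$ of a finite set. Hence, up to a null set, the support of $\mu$ splits into finitely many non-null parts, on each of which every element of $U'$ varies by $O(C)$. The elements of $\Omega(U')$ are exactly the maps defined by these parts. In particular $\Omega(U')$ is finite, and for $U'\subset U''$ the restriction $\Omega(U'')\to\Omega(U')$ is onto.

We claim that $|\Omega(U')|\leq2n+1$. We may assume that $U'$ is spanned by $u_{g_1},\dots,u_{g_m}$. A generic convex combination $u$ of these functions, with constant coefficients, takes distinct values under distinct elements of $\Omega(U')$. The function $f+u$ is a convex combination of distance functions, so Lemma~\ref{lm:pierce} applies to $u$. The length of $I_u(z,z')$ is linear in $u$, so by Lemma~\ref{lm:short} it is almost surely $O(C)$. Thus $u$ is almost surely within $O(C)$ of a set of $2n+1$ numbers, and the claim follows.

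Let $\Omega$ be the set of linear maps $U\to\Lambda$ whose restriction to every $U'$ lies in $\Omega(U')$. By the above, $|\Omega|\leq2n+1$ and $\Omega$ surjects onto every $\Omega(U')$. If $E$ is not null, then neither is a suitable $O(C)$-neighborhood of $gE$, for any $g\in\Gamma$. So $\Gamma$ permutes $\Omega$, and $\Gamma^\circ$ fixes it pointwise. By \eqref{eq:cocycle}, the map $g\mapsto\lambda(u_g)$ is a homomorphism $\Gamma^\circ\to\Lambda$ for each $\lambda\in\Omega$. It vanishes on $\Gamma_1=[\Gamma^\circ,\Gamma^\circ]$. Hence, for $g\in\Gamma_1$, the set $\Omega(\R u_g)$ consists of the zero map, which is the assertion.
\end{proof}

\section{The Helly property for random balls}\label{sec:helly}

Suppose that two independent random balls usually meet. We want a point that lies in most of the balls and is computed from a controlled number of samples, so that almost invariance is retained. The center of one sample need not work, since new balls may miss it. In that case we keep a record of the failure and try again.

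\begin{lm}\label{lm:helly}
Let $X$ be an $(n,C)$-thin injective space, let $m\geq2$, and put $M=1+m+\dots+m^{n+1}$. There is an equivariant map $Q$ from lists of $M$ balls to $X$ with the following properties.
\begin{enumerate}
\item Moving each ball by at most $\eta$ moves $Q$ by at most $L\eta$, where $L$ depends only on $n$.
\item Let $\nu$ be a measure on the set of balls such that two independent samples fail to meet with probability at most $\delta$. If $B_1,\dots,B_M$ and $(z,r)$ are independent samples from $\nu$, then
\[
\mathbb P\bigl\{d(Q(B_1,\dots,B_M),z)>r+2D\bigr\}\leq M^2\delta+\frac{n+1}{m}.
\]
\end{enumerate}
\end{lm}

\begin{proof}
Let $q_0$ be the first coordinate of $B_1$. Divide the other balls into batches $\mathcal B_0,\dots,\mathcal B_n$, where $\mathcal B_k$ has $m^{n+1-k}$ members. For $k=0,\dots,n$ put
\[
\rho_k=\max_{(z',r')\in\mathcal B_k}\bigl(d(q_k,z')-r'\bigr)^+,\qquad
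q_{k+1}=\cen\bigl(\mathcal B_0,\dots,\mathcal B_k,(q_0,\rho_0),\dots,(q_k,\rho_k)\bigr).
\]
Define $Q=q_{n+1}$. Equivariance and (1) follow from the corresponding properties of centers.

For (2), regard $(z,r)$ as a last batch $\mathcal B_{n+1}$. Call an outcome \textbf{good} if
\begin{enumerate}[(a)]
\item the balls in $\mathcal B_0,\dots,\mathcal B_{n+1}$ pairwise meet, and
\item for every $k\leq n$, each ball in $\mathcal B_{k+1},\dots,\mathcal B_{n+1}$ meets $(q_k,\rho_k)$.
\end{enumerate}
Condition (a) fails with probability at most $M^2\delta$. The point $q_k$ is independent of $\mathcal B_k,\dots,\mathcal B_{n+1}$. Given $q_k$, the numbers $d(q_k,z')-r'$ attached to the balls in these batches are independent and identically distributed. If (b) fails for $k$, then their maximum is not attained in $\mathcal B_k$. By symmetry, the probability of this is at most the proportion of these balls lying outside $\mathcal B_k$, which is at most $1/m$.

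Consider a good outcome. We check by induction on $k$ that the balls defining $q_{k+1}$ pairwise meet, and hence contain $q_{k+1}$. The ball $(q_k,\rho_k)$ meets the balls defining $q_k$, because they contain $q_k$. It meets those in $\mathcal B_k$ by the definition of $\rho_k$. The other new pairs are covered by (a) and (b).

Suppose that $\rho_k>D$ for all $k\leq n$. Choose $(z_k,r_k)\in\mathcal B_k$ with $d(z_k,q_k)=r_k+\rho_k$. For $k<l$ we have
\[
d(z_k,q_l)\leq r_k<r_k+\rho_l-D,\qquad d(q_k,q_l)\leq\rho_k<\rho_k+\rho_l-D,
\]
and the second estimate also holds for $k=l$. The balls $(z_k,r_k)$ and $(q_k,\rho_k)$ pairwise meet, so they contradict Lemma~\ref{lm:chain}.

Hence $\rho_k\leq D$ for some $k$. Using (b), we get
\[
d(Q,z)\leq d(q_{n+1},q_k)+d(q_k,z)\leq r+2\rho_k\leq r+2D.\qedhere
\]
\end{proof}

\section{An almost invariant measure gives an almost fixed point}\label{sec:fix}

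We return to the setting of Section~\ref{sec:seq}.

\begin{pr}\label{pr:main}
Suppose that $\Gamma\leq\mathbf G$ preserves a sequence of measures $\mu$ on $X$ at some rate. Then there is a sequence of points $y$ such that $d(y,gy)=O(C)$ for every $g\in\Gamma_n$.
\end{pr}

\begin{proof}
We construct measures $\mu_0=\mu,\mu_1,\dots,\mu_n$ on $X$. We denote a median and a pairing of $\mu_j$ by $y_j$ and $\pi_j$, and put $f_j=d(y_j,\cdot)$. The measures will satisfy the following conditions.
\begin{enumerate}[(i)]
\item The group $\Gamma_j$ preserves $\mu_j$ at some rate.
\item There is a nonnegative $\kappa=O(C)$ such that, for $j<l$ and independent $z\sim\mu_j$ and $w\sim\mu_l$, we have $d(z,w)\leq f_j(z)+\kappa$ with probability tending to $1$.
\end{enumerate}

Suppose that $\mu_0,\dots,\mu_l$ have been constructed, and let $\eps$ be the maximum of the rates in (i). Choose $j\in\{0,\dots,l\}$ uniformly, then choose $z\sim\mu_j$, and let $\nu$ be the law of the ball $(z,f_j(z)+\kappa)$. Two such balls with the same $j$ meet, since both contain $y_j$. Together with (ii), this shows that two independent samples from $\nu$ fail to meet with probability $\delta$ tending to $0$.

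The group $\Gamma_{l+1}$ preserves $\nu$ at rate $\eps$. Indeed, let $g\in\Gamma_{l+1}$ and $j\leq l$. By (i), we can couple $z,\tilde z\sim\mu_j$ so that $d(gz,\tilde z)=O(C)$ almost surely. Since $g\in\Gamma_{j+1}$, Proposition~\ref{pr:kernel} applied to $\Gamma_j$ and $\mu_j$ gives, almost surely,
\[
f_j(z)=d(gy_j,gz)=d(gy_j,\tilde z)+O(C)=f_j(\tilde z)+O(C).
\]
So the balls $(gz,f_j(z)+\kappa)$ and $(\tilde z,f_j(\tilde z)+\kappa)$ are almost surely within $O(C)$ of each other.

Let $m$ tend to infinity so slowly that the number $M$ of Lemma~\ref{lm:helly} satisfies $M^2\delta\to0$ and $M\eps\to0$. Let $\mu_{l+1}$ be the law of $Q(B_1,\dots,B_M)$ for independent samples from $\nu$. Coupling each of the $M$ samples separately, and using equivariance and Lemma~\ref{lm:helly}(1), we see that $\Gamma_{l+1}$ preserves $\mu_{l+1}$ at rate $M\eps$. By Lemma~\ref{lm:helly}(2), condition (ii) holds with $\kappa+2D$ in place of $\kappa$. This completes the construction.

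We now show that one of the measures is concentrated near its median. Let $t_j$ be the least number with $\mu_j\{f_j\leq t_j\}\geq3/4$, so that $\mu_j\{f_j\geq t_j\}\geq1/4$. Suppose that no $t_j$ is $O(C)$. Put $C'=C+\kappa$ and $D'=6(n+1)C'$. Then $t_j>D'+\kappa$ for all $j$. Choose independent pairs $(z_j,z_j')\sim\pi_j$ for $0\leq j\leq n$. With probability at least $4^{-(n+1)}$, we have $f_j(z_j')\geq t_j$ for all $j$. By (ii), there is an outcome for which, in addition,
\[
d(z,w)\leq f_j(z)+\kappa\qquad\text{whenever } j<l,\ z\in\{z_j,z_j'\},\ w\in\{z_l,z_l'\}.
\]
The balls $(z_j,f_j(z_j))$ and $(z_j',f_j(z_j'))$ then satisfy the conditions of Lemma~\ref{lm:chain} with $C'$ and $D'$. Condition (1) holds because $\pi_j$ is a pairing, (2) follows from the last display, and (3) follows from the last display and $f_l(z_l')>D'+\kappa$. Since $X$ is $(n,C')$-thin, this is a contradiction.

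So $t_j=O(C)$ for some $j\leq n$. Let $g\in\Gamma_n\leq\Gamma_j$. By (i), the balls of radius $t_j+O(C)$ about $y_j$ and about $gy_j$ both have $\mu_j$-measure greater than $1/2$. They therefore intersect, and $d(y_j,gy_j)=O(C)$.
\end{proof}

\section{Subgroups of the ultraproduct}\label{sec:alg}

In this section we make two further assumptions on the actions of $G_i$ on $X_i$.
\begin{enumerate}[(P1)]
\item For every $k\in\mathbb N$ there is a constant $b(k)$ such that each point of $X_i$ is moved at most $kC_i$ by at most $b(k)$ elements of $G_i$.
\item Elements of $G_i$ with translation length zero have finite order.
\end{enumerate}
By (P1) and Lemma~\ref{lm:elliptic}, finite subgroups of $G_i$ have order at most $b(1)$. Hence locally finite subgroups of $\mathbf G$ are finite, and an element $g\in\mathbf G$ with $\tau(g_i)=0$ has finite order.

An \textbf{FC-group} is a group whose conjugacy classes are finite. By a theorem of B.~H.~Neumann, the torsion elements of an FC-group form a locally finite subgroup containing the commutator subgroup \cite[Section~14.5]{Robinson}.

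\begin{lm}\label{lm:central}
Let $\Gamma\leq\mathbf G$, and let $A$ be a normal FC-subgroup of $\Gamma$ with torsion subgroup $F$. Then $F$ is finite, and a finite index subgroup of $\Gamma$ acts trivially on $A/F$ by conjugation.
\end{lm}

\begin{proof}
The group $F$ is locally finite, hence finite, and $A/F$ is torsion-free abelian. Every element of $A$ has a positive power in the center $Z$ of $A$: some power centralizes $F$, and the $|F|$-th power of that element is central. So it suffices to find a finite index subgroup acting trivially on $Z$ modulo torsion.

A finite set $E\subset Z$ is represented by finite sets $E_i\subset G_i$ of commuting elements. By Lemma~\ref{lm:norm}, we can choose $E$ so that the dimension of $V_i=V(\langle E_i\rangle)$ is as large as possible. Enlarging $E$ then does not change $V_i$. We obtain a homomorphism $\iota\colon Z\to\prod_\omega V_i$. Elements of its kernel have translation length zero, so they have finite order.

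For $g\in\Gamma$, conjugation gives a linear isometry from $V_i$ onto $V(\langle g_iE_ig_i^{-1}\rangle)$. The latter is a subspace of $V(\langle E_i\cup g_iE_ig_i^{-1}\rangle)=V_i$ of full dimension. Thus $\Gamma$ acts on $\prod_\omega V_i$ by sequences of linear isometries, and $\iota$ is equivariant. By Lemma~\ref{lm:norm}, the kernel of this action has index at most $(2n)!$.
\end{proof}

\begin{lm}\label{lm:heis}
Let $g,h\in\mathbf G$ normalize a finite subgroup $F$, and suppose that $[g,h]$ commutes with $g$ and $h$ modulo $F$. Then $[g,h]$ has finite order.
\end{lm}

\begin{proof}
The hypothesis consists of finitely many relations, so it holds for $g_i,h_i,F_i$. Fix such an $i$. For every $m$ we have $[g_i,h_i]^{m^2}\in[g_i^m,h_i^m]F_i$. The displacement of a given point under these elements grows at most linearly in $m$. Hence $\tau([g_i,h_i])=0$.
\end{proof}

\begin{pr}\label{pr:solvable}
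Let $\Gamma\leq\mathbf G$ have a finite series of normal subgroups in which every factor is abelian or locally finite. Then some finite index subgroup of $\Gamma$ has finite commutator subgroup.
\end{pr}

\begin{proof}
By induction on the length of the series, we may assume that the conclusion holds for a normal subgroup $N$ with $\Gamma/N$ abelian or locally finite. Let $A$ consist of the elements of $N$ with finitely many $N$-conjugates. It is an FC-group, it is normal in $\Gamma$, and it has finite index in $N$. Let $F$ be its torsion subgroup. By Lemma~\ref{lm:central}, the subgroup $\Gamma'$ of elements acting trivially on both $A/F$ and $N/A$ has finite index. It contains $A$.

Suppose that $\Gamma/N$ is locally finite. Then every finitely generated subgroup of $\Gamma'/F$ has center of finite index. By Schur's theorem \cite[10.1.4]{Robinson}, the group $[\Gamma',\Gamma']$ is locally finite, hence finite.

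Suppose that $\Gamma/N$ is abelian. Then $\Gamma'/F$ is nilpotent. The preimage $F'\leq\Gamma'$ of its torsion subgroup is locally finite, hence finite. If the torsion-free nilpotent group $\Gamma'/F'$ were not abelian, it would contain a nontrivial central commutator, contrary to Lemma~\ref{lm:heis}. So $[\Gamma',\Gamma']\leq F'$.
\end{proof}

Let $S_i\subset G_i$ be finite symmetric sets, with no bound on their size. Their \textbf{limit group} is the subgroup of $\mathbf G$ formed by the sequences $g_i\in\langle S_i\rangle$ of bounded word length.

\begin{lm}\label{lm:transfer}
If the limit group $\Gamma$ has a finite index subgroup with finite commutator subgroup, then $\langle S_i\rangle$ is virtually abelian for $\omega$-almost all $i$.
\end{lm}

\begin{proof}
Passing to the normal core, we find a finite normal subgroup $F$ of $\Gamma$ such that $\overline\Gamma=\Gamma/F$ has an abelian normal subgroup $A$ of finite index. The corresponding finite subgroup $F_i$ is normalized by $S_i$, since otherwise a sequence of generators would fail to normalize $F$. Put $H_i=\langle S_i\rangle/F_i$.

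Let $A'$ be the centralizer of $A$ in $\overline\Gamma$. Its elements have finite conjugacy classes in $\overline\Gamma$. As it has finite index, $A'$ is the centralizer of a finite subset of $A$. Add coset representatives of $A$ in $A'$ to this subset, and take all conjugates. We obtain a finite conjugation invariant set $E$ whose centralizer is the center of $A'$, and is thus abelian.

As before, $H_i$ permutes the corresponding set $E_i$ by conjugation. The centralizer of $E_i$ has index at most $|E|!$, so it is generated by its elements of word length at most $2\,|E|!$. Any two of these commute, since otherwise we would get two noncommuting elements of $\overline\Gamma$ centralizing $E$. Hence $H_i$ is virtually abelian. So is $\langle S_i\rangle$, as it is finitely generated and $F_i$ is finite.
\end{proof}

\section{Proofs of Theorems \ref{thm:A}--\ref{thm:C}}\label{sec:proofs}

\begin{proof}[Proof of Theorem~\ref{thm:C}]
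Suppose that the statement fails for some $n$. For each $i$, take a counterexample $X_i$, $C_i$, $\mu_i$ for $\eps=1/i$ and $K=i$, and denote its set $T$ by $T(i)$. Let $G_i$ be the isometry group of $X_i$, and let $\Gamma\leq\mathbf G$ be generated by the sequences with $g_i\in T(i)$. It preserves $\mu$ at rate $1/i$. Let $y$ be given by Proposition~\ref{pr:main}.

The $e$-th power of any element of $\Gamma_j$ lies in $\Gamma_j^\circ$. By induction, every sequence with $g_i\in T(i)_j$ lies in $\Gamma_j$. By assumption, we can choose $g_i\in T(i)_n$ with $d(y_i,g_iy_i)>iC_i$. This contradicts $d(y,gy)=O(C)$. For the last assertion, a space of topological dimension at most $n$ is $(n,0)$-thin.
\end{proof}

\begin{proof}[Proofs of Theorems~\ref{thm:A} and \ref{thm:B}]
It suffices to bound $\Fol(S)$. If one of the theorems fails, then there are groups $G_i$ and finite symmetric sets $S_i\subset G_i$ such that $\Fol(S_i)<1/i^2$ and no $\langle S_i\rangle$ is virtually abelian.

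We first check that we are in the setting of Section~\ref{sec:alg}. For Theorem~\ref{thm:A}, the group and the space do not depend on $i$, and we apply Lemma~\ref{lm:cobounded}. For Theorem~\ref{thm:B}, let $X_i$ be the injective hull of the vertex set of the $i$-th Helly graph, and let $C_i=0$. The action extends to $X_i$, which is $(n,0)$-thin. Point stabilizers have bounded orbits, so (P1) holds with $b(k)=b$. By \cite{Haettel}, an automorphism of a Helly graph of finite combinatorial dimension has either bounded orbits or positive translation length. This gives (P2).

Choose finite subsets of $\langle S_i\rangle$ witnessing $\Fol(S_i)<1/i^2$. Let $\mu_i$ be the image of the uniform measure on the $i$-th set under an orbit map to $X_i$. An element of word length $\ell$ moves $\mu_i$ by at most $\ell/i^2$ in total variation. Let $\Gamma$ be the limit group of the sets $S_i$, and let $\widehat\Gamma\geq\Gamma$ be the group of sequences of word length $O(i)$. Then $\widehat\Gamma$ preserves $\mu$ at rate $1/i$. By Proposition~\ref{pr:main}, there is $y$ such that $d(y,gy)=O(C)$ for all $g\in\widehat\Gamma_n$.

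We claim that $\Gamma_n$ is an FC-group. Let $g\in\Gamma_n$. Choose $h_i\in B_{S_i}(i)$ maximizing the displacement of $y_i$ under $h_ig_ih_i^{-1}$. Since $g\in\widehat\Gamma_n$ and $\widehat\Gamma_n$ is normal in $\widehat\Gamma$, this maximum is at most $kC_i$ for some constant $k$. So every $\Gamma$-conjugate of $g$ moves $y$ by at most $kC$. By (P1), there are at most $b(k)$ such conjugates.

It follows that $[\Gamma_n,\Gamma_n]$ is locally finite. Hence every factor of the series
\[
\Gamma=\Gamma_0\geq\Gamma_0^\circ\geq\Gamma_1\geq\Gamma_1^\circ\geq\dots\geq\Gamma_n\geq[\Gamma_n,\Gamma_n]\geq1
\]
is abelian or locally finite. By Proposition~\ref{pr:solvable} and Lemma~\ref{lm:transfer}, the group $\langle S_i\rangle$ is virtually abelian for $\omega$-almost all $i$. This is a contradiction.
\end{proof}

\section{Volume entropy}\label{sec:entropy}

The passage from growth of groups to growth of volume is the standard one, due to Gromov \cite{Gromov}.

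\begin{proof}[Proof of Theorem~\ref{thm:D}]
Fix a point $x$ in the universal cover of $M$. Let $N(R)$ be the number of elements of $\pi_1(M)$ moving $x$ by at most $R$. Since $M$ is compact, $h(M)=\lim_{R\to\infty}\frac1R\log N(R)$. The elements moving $x$ by at most $3\diam(M)$ form a finite symmetric generating set of $\pi_1(M)$. Let $S$ be its image in $G$. Then $|B_S(m)|\leq N(3m\diam(M))$ for every $m$. The group $\langle S\rangle$ is not virtually abelian, so Theorem~\ref{thm:A} gives
\[
3\,h(M)\diam(M)\geq\ent(S)\geq\log(1+\eps).\qedhere
\]
\end{proof}

\end{document}
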